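# High-Precision Transient Distributions of Markov Chains in $\tilde O(m\sqrt n)$ Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the time-$t$ distribution of any continuous-time or lazy Markov chain with $n$ states and $m$ transitions can be computed to $\ell_1$ error $\epsilon$ in time

$$m\sqrt n\cdot\log^{O(1)}(nt/\epsilon),$$

where $t$ is measured in units of the fastest rate. No reversibility or mixing assumption is needed. For arbitrary discrete-time chains, $\sqrt n$ is replaced by $n$. Under the $k$-cycle hypothesis, the resulting exponents $m^{3/2}$ and $m^2$ are both optimal, even for a single transition probability of an Eulerian graph. This gives a conditional negative answer to the question of [Ahmadinejad-Peebles-Pyne-Sidford-Vadhan FOCS'23] on high-precision random walk probabilities in nearly linear time.

The algorithm integrates the resolvent around the unit circle. Each resolvent is applied by sparsified squaring, which we analyze with augmented matrices resembling those of [Peng-Song STOC'22]. A new bound on the pseudospectra of Eulerian graphs shows that about $\sqrt n$ resolvents suffice.

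## 1 Introduction

Solvers for directed Laplacians have made many quantities of a non-reversible Markov chain computable in nearly linear time, up to logarithms of condition numbers. Examples are stationary distributions, PageRank vectors and hitting times [CKP+16, CKK+18, PS22]. All of these aggregate the walk over time.

The distribution at one prescribed time is less well understood. It equals $(P^\top)^\ell p$ for a transition matrix $P$, and $e^{\tau Q^\top}p$ for a generator $Q$. Stepping through $t$ units of time costs $mt$, and repeated squaring costs $n^\omega\log t$. For reversible chains, Orecchia, Sachdeva and Vishnoi [OSV12] apply the exponential in nearly linear time. For directed graphs, Ahmadinejad, Peebles, Pyne, Sidford and Vadhan [APP+23] sparsify $P^\ell$ in time polynomial in $1/\epsilon$. They ask whether an entry of $P^\ell$ can be estimated to high precision in nearly linear time.

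In this paper we determine the exponent of the high-precision problem, with a lower bound that rests on a standard hypothesis. Call $P$ *lazy* if $P_{uu}\ge1/2$ for all $u$. The notation $\tilde O$ hides powers of $\log(nt/\epsilon)$.

**Theorem 1.1.** *Let $P$ be an $n\times n$ stochastic matrix with $m$ nonzero entries, $p$ a probability vector, $t\ge1$ and $\epsilon\in(0,1/2)$. Put $r=\sqrt n$ if $P$ is lazy and $r=n$ otherwise. In time $\tilde O(mr)$ we can compute $\tilde O(r)$ vectors $y_i$ for which the following holds with high probability. Given any integer $0\le\ell\le t$, we can compute in time $\tilde O(r)$ scalars $c_i$ with*

$$\Big\|\sum_i c_iy_i-(P^\top)^\ell p\Big\|_1\le\epsilon .$$

*The same holds for $e^{\tau(P^\top-I)}p$ with real $\tau\in[0,t]$. It also holds in the $\ell_\infty$ norm for $P^\ell f$ and $e^{\tau(P-I)}f$, where $f\in[-1,1]^n$ is given in place of $p$.*

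If $q\ge\max_u|Q_{uu}|$, then $P=I+Q/(2q)$ is lazy and $e^{\tau Q}=e^{2q\tau(P-I)}$. So every continuous-time chain falls under the case $r=\sqrt n$. To our knowledge, no subquadratic high-precision algorithm was known for sparse non-reversible chains and polynomially large $t$. Repeated squaring cannot give one for any value of $\omega$.

The *$k$-cycle hypothesis* [AHR+19] says that for every $\delta>0$ there is a $k$ such that $k$-cycles in digraphs with $m$ arcs cannot be detected in time $O(m^{2-\delta})$.

**Theorem 1.2.** *Let $c\ge1$. Consider the random walk matrices $P$ of strongly connected Eulerian digraphs with $M$ arcs and integer weights $O(M)$, and let $\ell=O(M)$. Suppose that one prescribed entry of $P^\ell$ can be computed to additive error $\epsilon$ in time $M^c\log^{O(1)}(M/\epsilon)$. Then for every fixed $k\ge3$, $k$-cycles can be detected in time $m^c\log^{O(1)}m$.*

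*If the assumption holds instead for $((I+P)/2)^\ell$, or for $e^{\ell(P-I)}$, then $k$-cycles can be detected in time $m^{c+1/2}\log^{O(1)}m$.*

Under the hypothesis, both bounds of Theorem 1.1 are therefore optimal as functions of $m$, up to $m^{o(1)}$. A positive answer to the question of [APP+23] would already detect triangles in nearly linear time. We make no optimality claim for dense chains, where fast matrix multiplication helps.

One step of our analysis is phrased with augmented matrices, as in Peng and Song [PS22]. They control the errors of repeated squaring by writing the powered matrix as a Schur complement of a larger matrix made of copies of the original. We use such copies to solve systems with a complex shift. We then eliminate vertices along cycles to bound the number of shifts needed. This second step shows that a lazy chain has few resonant frequencies (Theorem 5.3), a fact that involves no algorithm.

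### 1.1 Related Works

The standard methods for transient distributions are uniformization, Krylov iterations, and scaling and squaring [MV03]. Their worst-case cost is polynomial in $t$ or at least quadratic in $n$. The best bound announced on $\omega$ is $9/4$ [OAI26]. In exact arithmetic, Krylov methods stop after $n$ steps, which gives about $mn$ operations, but this guarantee does not carry over to short numbers [MMS18]. So the case $r=n$ of Theorem 1.1 is new only in that it needs polylogarithmic precision. The case $r=\sqrt n$ is new in either model.

Contour integration of the resolvent is classical, and contours adapted to pseudospectra appear in [TE05, GLN20]. Integrating an oscillatory factor exactly against local polynomials goes back to Filon [Fil30]. Our contribution here is the worst-case bound on the number of pieces.

The squaring identity we use is due to Peng and Spielman [PS14]. Measuring errors in a sum of forms, one per elimination level, comes from [CKK+18]. Cyclic lifts of Eulerian graphs were used for high-precision walks in small space in [AKM+20], and [Yan26] is recent work in that model. The lifts there are not applied in nearly linear time. Singular value approximation and its behavior under products are from [APP+23], where a squaring solver is analyzed for normal matrices. We need one for non-normal matrices and complex shifts, so we give a proof.

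Dmitriev and Dynkin [DD46] confine the eigenvalues of a generator to a sector of slope $O(n)$. Cohen et al. [CKP+16] bound the asymmetry of an Eulerian Laplacian in Frobenius norm by decomposing it into cycles. Lemma 5.1 is a trace-norm counterpart of that bound. Our lower bound adapts a device of Potechin and Shallit [PSh20], who record a vertex in the length of a path to reduce triangle detection to unary automata.

## 2 Preliminaries

### 2.1 Notation

**General.** We fix $N=nt/\epsilon$, $\beta=\epsilon/(20t)\le1/40$ and $\gamma=1-\beta$. We count arithmetic operations. Appendix B explains why the steps introduced here need only $O(\log^2N)$-bit numbers.

**Matrices.** The norm $\|\cdot\|$ is the Euclidean or operator norm, and $\|v\|_Y=(v^*Yv)^{1/2}$ for $Y\succeq0$. We write $\operatorname{Im}X=(X-X^*)/(2\mathrm i)$, and $s_{\min}(X)$ for the least singular value.

**Defects.** For $\|X\|\le1$ let $\mathcal D[X]=I-X^*X\succeq0$. Then

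$$\mathcal D[X^2]=\mathcal D[X]+X^*\mathcal D[X]X,\qquad \mathcal D[X],\ \mathcal D[X^*]\preceq 2I-X-X^*. \tag{1}$$

The two inequalities hold because the differences are $(I-X)^*(I-X)$ and $(I-X)(I-X)^*$.

### 2.2 Eulerian Graphs, Symmetrizations

A nonnegative matrix $A$ is *Eulerian* if its row sums and column sums form the same positive vector $d$. With $D=\operatorname{diag}(d)$, put

$$W=D^{-1/2}AD^{-1/2},\qquad U=I-\tfrac12(W+W^\top).$$

Then $\|W\|\le1$. For $v=D^{1/2}x$ we have $v^*Wv=x^*Ax$ and $v^*Uv=\frac12\sum_{a,b}A_{ab}|x_a-x_b|^2$.

We say that $A$ *has heavy loops* if $A_{uu}\ge d_u/4$ for all $u$. In that case $A-D/4$ is Eulerian, so $\|W-I/4\|\le3/4$. Squaring this bound gives

$$U\preceq2\,\mathcal D[W]. \tag{2}$$

### 2.3 Sparsification

**Definition 2.1** ([APP+23], up to a constant factor in $\sigma$). For $\|X\|\le1$, a matrix $\tilde X$ is a *$\sigma$-approximation* of $X$ if for all complex $u,v$,

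$$|u^*(\tilde X-X)v|\le\sigma\,\|u\|_{\mathcal D[X^*]}\,\|v\|_{\mathcal D[X]}.$$

The relation is preserved by taking adjoints, and by multiplying both matrices by a scalar of modulus at most $1$. We use two black boxes.

**Theorem 2.2** ([APP+23]). *Let $A$ be Eulerian and strongly connected, with $m$ nonzero entries that are integers in $[1,w]$. Given $\ell\ge1$ and $\sigma\in(0,1)$, one can compute with high probability a $\sigma$-approximation of $W^\ell$, as a list of its nonzero entries, in time $m\cdot\operatorname{poly}(\log(nw\ell),1/\sigma)$.*

**Theorem 2.3** (Personalized PageRank; [CKP+16] with the solver of [CKK+18]). *Let $P$ be stochastic with $m$ nonzero entries, and let $\beta,\zeta\in(0,1)$. One can compute with high probability a vector within $\ell_1$ distance $\zeta$ of $(I-(1-\beta)P^\top)^{-1}\mathbf 1$ in time $m\log^{O(1)}(n/(\beta\zeta))$.*

We call these routines $O(\log N)$ times and condition on their success. If $\log N>n$, dense linear algebra can replace them within our time bounds.

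### 2.4 Sufficiency of Eulerian Graphs

**Lemma 2.4.** *In time $\tilde O(m)$ we can build a strongly connected Eulerian matrix $A$ on the states of $P$ and one extra state, with the following properties.*

1. *It has $O(m)$ nonzero entries, all integers bounded by $N^{O(1)}$.*
2. *Each original row of $D^{-1}A$ is within total variation distance $2\beta$ of the same row of $P$.*
3. *If $P$ is lazy, then $A$ has heavy loops.*

The proof is in Appendix A. In Sections 3 to 5, $W$ denotes the normalization of this matrix or of its transpose, and $n$ denotes its dimension.

## 3 Overview

### 3.1 Integrating the Resolvent

Let $g(z)$ be $z^\ell$ or $e^{\tau(z-1)}$. In both cases $|g|\le1$ on the unit circle. Since $\|\gamma W\|<1$,

$$g(\gamma W)=\frac1{2\pi\mathrm i}\oint_{|z|=1}g(z)\,(zI-\gamma W)^{-1}\,dz. \tag{3}$$

The factor $g$ can oscillate about $t$ times, but it is an explicit scalar function. Only the resolvent has to be computed. Put

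$$s(\theta)=s_{\min}(e^{\mathrm i\theta}I-\gamma W)\in[\beta,2].$$

On an arc of length $s(\theta)/2$ starting at $e^{\mathrm i\theta}$, the Taylor series of the resolvent converges geometrically. Algorithm 1 covers the circle with such arcs. Their number is proportional to $\int d\theta/s(\theta)$.

> **Algorithm 1:** Transient$(W,b)$
>
> 1. Set $\theta_1=-\pi$, $k=1$ and $d_0=\Theta(\log N)$.
> 2. While $\theta_k<\pi$:
>    - Let $z_k=e^{\mathrm i\theta_k}$, and write $R_k=(z_kI-\gamma W)^{-1}$.
>    - Find $\nu_k\in[\|R_k\|/2,\ 2\|R_k\|]$ by the power method, and set $h_k=1/(4\nu_k)$.
>    - Store $y_{k,j}\approx(h_kR_k)^jb$ for $j=1,\dots,d_0$.
>    - Set $\theta_{k+1}=\min(\theta_k+h_k,\pi)$ and increase $k$.
> 3. On a query $g$, return $\sum_{k,j}c_{k,j}\,y_{k,j}$, where the integral below runs along the circle:
>
> $$c_{k,j}=\frac1{2\pi\mathrm i\,h_k}\int_{z_k}^{z_{k+1}}g(z)\Big(\frac{z_k-z}{h_k}\Big)^{j-1}dz .$$

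Two tasks remain: applying $R_k$ quickly, and bounding the number of arcs.

### 3.2 Shifted Systems via Sparsified Squaring

Fix $z$ with $|z|=1$ and put $V=\bar z\gamma W$, so that $(zI-\gamma W)^{-1}=\bar z(I-V)^{-1}$. The identity of [PS14],

$$(I-V)^{-1}=\tfrac12\big(I+(I+V)(I-V^2)^{-1}(I+V)\big),$$

suggests the following recursion. Set

$$J=\lceil2\log_2(1/\beta)\rceil,\qquad\sigma=\frac1{128(J+1)^2},\qquad V_j=V^{2^j}.$$

For $0<j<J$ let $W_j$ be a $\sigma$-approximation of $W^{2^j}$, and let $\tilde V_j=(\bar z\gamma)^{2^j}W_j$. Also let $\tilde V_0=V$ and $\tilde V_J=0$. The matrices $W_j$ do not depend on $z$.

> **Algorithm 2:** Precondition$(j,y)$
>
> 1. If $j=J$, return $y$.
> 2. Let $x=$ Precondition$(j+1,(I+\tilde V_j)y)$.
> 3. Return $\frac12\big(y+(I+\tilde V_j)x\big)$.

**Theorem 3.1.** *After $\tilde O(m)$ preprocessing time, the following holds with high probability. Given any $|z|=1$, any vector $y$ and any $\zeta\in(0,1/2)$, we can compute $(zI-\gamma W)^{-1}y$ to error $\zeta\|y\|$ in time $\tilde O(m\log(1/\zeta))$. The same holds for the adjoint.*

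Comparing each level only with the next can lose a constant factor per level. Section 4 avoids this by comparing any two levels directly, inside one augmented matrix.

### 3.3 Counting the Arcs

Small values of $s(\theta)$ come from approximate eigenvectors of frequency $\theta$. Consider frequencies near $\varphi$ and residuals at most $\delta$. There is room for only about $\varphi/\delta$ distinguishable frequencies.

For a lazy chain, each such vector also has an antisymmetric form about $\varphi/\delta$ times larger than its symmetric form. We show that a ratio this large occurs in only about $n\delta/\varphi$ dimensions. The smaller of $\varphi/\delta$ and $n\delta/\varphi$ is at most $\sqrt n$.

## 4 Shifted Systems via Augmented Matrices

### 4.1 A Reformulation of Powering

For $b\ge1$, define the augmented matrix $\mathcal M_b$ on $b$ copies of $\mathbb C^n$ by

$$(\mathcal M_bx)_i=x_i-Vx_{i-1},\qquad i\in\mathbb Z/b\mathbb Z .$$

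Its Schur complement onto copy $0$ is $I-V^b$. The solution of $\mathcal M_bx=(y,0,\dots,0)$ is $x_i=V^iv$ for $0\le i<b$, where $v=(I-V^b)^{-1}y$. Adding the block rows of this system gives

$$(I-V)^{-1}y=\sum_{i<b}V^iv. \tag{4}$$

We bound a form on the left side by repeating it over the $b$ copies, where it telescopes.

**Lemma 4.1.** *For any matrix $V$ with $\|V\|<1$ and any integers $a,b\ge1$,*

$$\big\|\mathcal D[V^a]^{1/2}\,(I-V)^{-1}\,\mathcal D[(V^*)^b]^{1/2}\big\|\le4\sqrt{ab}.$$

*Proof.* Taking adjoints exchanges $a$ with $b$ and $V$ with $V^*$, so assume $a\le b$. Let $H=V^b$ and let $f$ be a unit vector. Put $y=\mathcal D[H^*]^{1/2}f$ and $v=(I-H)^{-1}y$.

Let $e=v^*(2I-H-H^*)v=2\operatorname{Re}v^*y$. By (1), $e\le2\|v\|_{\mathcal D[H^*]}\le2\sqrt e$. Hence $e\le4$, and (1) gives $\|v\|_{\mathcal D[H]}\le2$. Since $Hv=v-y$ and $\|y\|\le1$, we also get $\|Hv\|_{\mathcal D[H]}\le3$.

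The sequence $n_i=\|V^iv\|^2$ is nonincreasing, and these two bounds give $n_0-n_{2b}\le4+9=13$. By (4) and Cauchy-Schwarz,

$$\|(I-V)^{-1}y\|^2_{\mathcal D[V^a]}\le b\sum_{i<b}(n_i-n_{i+a})=b\sum_{i<a}(n_i-n_{b+i})\le13ab. \qquad\square$$

### 4.2 Accumulation of Errors

For $0\le j\le J$ define the positive definite matrices

$$Y_j=\sum_{i=j}^J2^{-i}\mathcal D[V_i],\qquad Y_j'=\sum_{i=j}^J2^{-i}\mathcal D[V_i^*].$$

We measure errors and inverses, respectively, by

$$[X]_j=\|Y_j'^{-1/2}XY_j^{-1/2}\|,\qquad\langle G\rangle_j=\|Y_j^{1/2}GY_j'^{1/2}\|.$$

From the definitions,

$$[XGX']_j\le[X]_j\langle G\rangle_j[X']_j,\qquad\langle GXG'\rangle_j\le\langle G\rangle_j[X]_j\langle G'\rangle_j,\qquad[X]_j\le[X]_{j+1}.$$

Let $\kappa=4(J+1)$, so that $\sigma\kappa=1/(32(J+1))$. Write $M_j=I-\tilde V_j$.

**Lemma 4.2.** *Each $M_j$ is invertible, and*

$$\langle2^j(I-V_j)^{-1}\rangle_j\le\kappa,\qquad\langle2^jM_j^{-1}\rangle_j\le2\kappa .$$

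*For $j<J$, the matrix $E_{j+1}=2^{-(j+1)}(\tilde V_{j+1}-\tilde V_j^2)$ satisfies $[E_{j+1}]_{j+1}\le4\sigma$.*

*Proof.* Each $\tilde V_j$ is a $\sigma$-approximation of $V_j$. For $j=J$ this holds because $\|V_J\|\le e^{-1/\beta}\le\sigma/2$, so that both defects of $V_J$ are at least $I/2$. Hence $F_j=\tilde V_j-V_j$ satisfies $[2^{-j}F_j]_j\le\sigma$.

Let $G=2^j(I-V_j)^{-1}$. Then $\langle G\rangle_j$ is the norm of the block matrix with blocks

$$2^{-(i+i')/2}\,\mathcal D[V_i]^{1/2}\,G\,\mathcal D[V_{i'}^*]^{1/2},\qquad j\le i,i'\le J .$$

Apply Lemma 4.1 to $V_j$ with $a=2^{i-j}$ and $b=2^{i'-j}$. It shows that each block has norm at most $4$, so $\langle G\rangle_j\le\kappa$. Since $\sigma\kappa\le1/2$, the series $\sum_{h\ge0}G(2^{-j}F_jG)^h$ converges to $2^jM_j^{-1}$. This gives the second bound.

For the last claim, write

$$2^{j+1}E_{j+1}=F_{j+1}-F_jV_j-V_jF_j-F_j^2 .$$

By (1), both $\|v\|_{\mathcal D[V_j]}$ and $\|V_jv\|_{\mathcal D[V_j]}$ are at most $\|v\|_{\mathcal D[V_{j+1}]}$, and likewise for the adjoints. Definition 2.1 also gives $\|F_jv\|\le\sigma\|v\|_{\mathcal D[V_j]}$ and $\|F_j^*u\|\le\sigma\|u\|_{\mathcal D[V_j^*]}$. So each of the four terms $X$ satisfies

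$$|u^*Xv|\le\sigma\|u\|_{\mathcal D[V_{j+1}^*]}\|v\|_{\mathcal D[V_{j+1}]}. \qquad\square$$

Let $Z_j$ be the linear map computed by Precondition$(j,\cdot)$.

**Lemma 4.3.** $\|Y_0^{1/2}(I-Z_0M_0)Y_0^{-1/2}\|\le1/4$.

*Proof.* Put $\Delta_j=2^{-j}(M_jZ_jM_j-M_j)$, so that $\Delta_J=0$. Fix $j<J$ and abbreviate

$$\hat M=I-\tilde V_j^2,\qquad E=E_{j+1},\qquad G=2^{j+1}M_{j+1}^{-1}.$$

Since $M_j^2-2M_j=-\hat M$, the recursion for $Z_j$ gives $\Delta_j=2^{-(j+1)}(\hat MZ_{j+1}\hat M-\hat M)$. Moreover $\hat M=(I+EG)M_{j+1}=M_{j+1}(I+GE)$. Substituting,

$$\Delta_j=(I+EG)\,\Delta_{j+1}\,(I+GE)+E+EGE .$$

By Lemma 4.2,

$$[\Delta_j]_j\le[\Delta_j]_{j+1}\le(1+8\sigma\kappa)^2[\Delta_{j+1}]_{j+1}+4\sigma(1+8\sigma\kappa).$$

As $(1+8\sigma\kappa)^{2J}\le e^{1/2}<2$, we obtain $[\Delta_0]_0\le8\sigma J$. Finally, $Z_0M_0-I=(I-V)^{-1}\Delta_0$. So the norm in the statement is at most $\kappa\cdot8\sigma J\le1/4$. $\square$

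*Proof of Theorem 3.1.* Compute the matrices $W_j$ by Theorem 2.2. One application of $Z_0$ then takes time $\tilde O(m)$. Starting from $x=0$, iterate $x\leftarrow x+Z_0(y-M_0x)$. By Lemma 4.3, the error shrinks by a factor of $4$ per step in the $Y_0$-norm. We have $\beta I\preceq Y_0\preceq2I$ and $\|M_0^{-1}\|\le1/\beta$, so $O(\log(1/(\beta\zeta)))$ steps suffice. For the adjoint, use $W^\top$ and $W_j^\top$. $\square$

## 5 Pseudospectra of Eulerian Graphs

In this section $A$ is any strongly connected Eulerian matrix of dimension $n\ge2$, and $\bar n=n\lceil\log_2n\rceil$.

### 5.1 Elimination Along Cycles

**Lemma 5.1.** *For every $\lambda>0$ there is a subspace of $\mathbb C^n$ of codimension at most $\bar n/\lambda$ on which*

$$|v^*(\operatorname{Im}W)v|\le\lambda\,v^*Uv .$$

*Proof.* Write $v=D^{1/2}x$. Let $L=D^{1/2}UD^{1/2}$, which is the Laplacian of the undirected graph with an edge of conductance $A_{ab}/2$ for each arc $(a,b)$. Let $\rho(a,b)$ be effective resistance in this graph. Effective resistance is a metric, and Foster's theorem gives $\sum_{a\ne b}\frac12A_{ab}\,\rho(a,b)=n-1$.

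Loops do not contribute to $\operatorname{Im}x^*Ax$. Decompose the rest of $A$ into simple directed cycles with positive weights. Put $\Omega(a,b)=\operatorname{Im}(\bar x_ax_b)$. Replacing the arcs $a\to b\to c$ by $a\to c$ changes the sum of $\Omega$ over a cycle by

$$\Omega(a,b)+\Omega(b,c)-\Omega(a,c)=\operatorname{Im}\big(\overline{(x_b-x_a)}\,(x_c-x_b)\big).$$

This has absolute value at most $\frac12|x_a-x_b|^2+\frac12|x_b-x_c|^2$.

Eliminate the vertices of each cycle in this way, following a balanced binary tree whose leaves are its arcs in order. The root is a loop, on which $\Omega$ vanishes. Each other node of the tree is an arc $(a,b)$ that stands for a segment of the cycle. For each such node, add an edge $\{a,b\}$ whose conductance is half the weight of the cycle. Let $C$ be the Laplacian of all these edges, over all cycles. Then

$$|\operatorname{Im}x^*Ax|\le x^*Cx .$$

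Each arc of a cycle lies in at most $\lceil\log_2n\rceil$ of its segments. The triangle inequality for $\rho$ and Foster's theorem therefore give $\operatorname{tr}(L^\dagger C)\le\bar n$. So the positive semidefinite matrix $L^{\dagger/2}CL^{\dagger/2}$ has at most $\bar n/\lambda$ eigenvalues above $\lambda$.

Require $L^{1/2}x$ to be orthogonal to the corresponding eigenvectors. Since $\ker L=\operatorname{span}(\mathbf 1)\subseteq\ker C$, every such $x$ satisfies $x^*Cx\le\lambda\,x^*Lx$. $\square$

### 5.2 Counting Approximate Eigenvectors

Fix $0<\delta\le1/5$, and define

$$\mathcal E_\delta=\{\theta\in[-\pi,\pi]:s_{\min}(e^{\mathrm i\theta}I-W)\le\delta\},\qquad\Lambda=64\pi\big(1+\ln(1/\delta)\big).$$

Call $\theta_1,\dots,\theta_k\in\mathcal E_\delta$ *separated* if their pairwise distances on the circle are at least $\Lambda\delta$. Put $z_i=e^{\mathrm i\theta_i}$. Choose unit vectors $v_i$ whose residuals $\xi_i=Wv_i-z_iv_i$ have norm at most $\delta$, and let $B=[v_1\cdots v_k]$. Since $\|Wv_i\|\ge1-\delta$,

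$$v_i^*\mathcal D[W]v_i\le2\delta. \tag{5}$$

**Lemma 5.2.** *For separated angles, $\|B^*B-I\|\le1/16$. In particular, $k\le n$.*

*Proof.* We have

$$(1-\bar z_iz_j)\,v_i^*v_j=v_i^*\mathcal D[W]v_j+\xi_i^*Wv_j+\bar z_i\,v_i^*\xi_j .$$

By (5) and Cauchy-Schwarz, $|z_i-z_j|\,|v_i^*v_j|\le4\delta$.

Fix $i$, and assign each $j\ne i$ to the side of $\theta_i$ on which it is closer. The $h$-th point on either side has $|z_i-z_j|\ge\frac2\pi h\Lambda\delta$. Since $k\le1/\delta$,

$$\sum_{j\ne i}|v_i^*v_j|\le\frac{4\pi}\Lambda(1+\ln k)\le\frac1{16}.$$

The claim follows from Gershgorin's theorem. $\square$

**Theorem 5.3.** *The Lebesgue measure of $\mathcal E_\delta$ is $O(\delta\,n\log(1/\delta))$. If $A$ has heavy loops, it is*

$$O\big(\delta\sqrt{n\log n\,\log(1/\delta)}\big).$$

*Proof.* If a subset of $\mathcal E_\delta$ has a maximal separated family of size $k$, then its measure is at most $2\Lambda\delta k$. So the first bound follows from Lemma 5.2.

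Now assume heavy loops. By (2) and (5), $v_i^*Uv_i\le4\delta$. Hence $1-\cos\theta\le5\delta\le1$ on $\mathcal E_\delta$, that is, $|\theta|\le\pi/2$. Since $W$ is real, $\mathcal E_\delta$ is symmetric, and it suffices to treat positive angles.

Fix $\varphi\ge16\delta$, and take a separated family of size $k\ge1$ in $\mathcal E_\delta\cap[\varphi,2\varphi]$. We claim that

$$k<128\,\bar n\,\delta/\varphi. \tag{6}$$

Let $\Theta=\operatorname{diag}(z_i)$ and $\Xi=[\xi_1\cdots\xi_k]$. Then

$$B^*(W-I)B=(\Theta-I)+(B^*B-I)(\Theta-I)+B^*\Xi .$$

Here $\operatorname{Im}\Theta\succeq\frac2\pi\varphi I$, and the middle term has norm at most $\varphi/8$. Taking imaginary parts,

$$B^*(\operatorname{Im}W)B\succeq\tfrac\varphi2I+\operatorname{Im}(B^*\Xi). \tag{7}$$

Suppose that (6) fails. Apply Lemma 5.1 with $\lambda=\varphi/(64\delta)$. The resulting subspace has codimension at most $k/2$, so its preimage under $B$ has dimension at least $k/2$. Let $\Pi$ be the orthogonal projection of $\mathbb C^k$ onto this preimage. Then

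$$\operatorname{tr}\big(\Pi B^*(\operatorname{Im}W)B\big)\le\lambda\operatorname{tr}(B^*UB)\le4\lambda\delta k=k\varphi/16 .$$

On the other hand, $|\operatorname{tr}(\Pi B^*\Xi)|\le\|\Pi\|_F\,\|B\|\,\|\Xi\|_F\le2\delta k$. By (7), the same trace is at least $k\varphi/4-2\delta k\ge k\varphi/8$. This contradiction proves (6).

So $\mathcal E_\delta\cap[\varphi,2\varphi]$ has measure at most $256\Lambda\bar n\delta^2/\varphi$. Put $\varphi_0=16\delta\sqrt{\Lambda\bar n}$. The angles in $[0,\varphi_0]$ contribute at most $\varphi_0$. The bands with $\varphi=2^i\varphi_0$, $i\ge0$, contribute at most $2\varphi_0$ in total. Including negative angles, the measure is at most $6\varphi_0$. $\square$

**Corollary 5.4.** *We have $\int_{-\pi}^\pi d\theta/s(\theta)=\tilde O(n)$. If $A$ has heavy loops, the integral is $\tilde O(\sqrt n)$.*

*Proof.* Let $\delta=2^i\beta$ with $i\ge0$. If $\delta\le s(\theta)<2\delta$, then $s_{\min}(e^{\mathrm i\theta}I-W)\le s(\theta)+\beta\le3\delta$. When $3\delta\le1/5$, these angles contribute at most $|\mathcal E_{3\delta}|/\delta$, which Theorem 5.3 bounds. Otherwise they contribute $O(1)$. There are $O(\log(1/\beta))$ values of $i$. $\square$

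## 6 The Full Algorithm

We now combine the two parts. All solves use Theorem 3.1 with $\zeta=N^{-c_0}$, for a large constant $c_0$.

**Lemma 6.1.** *With high probability, Algorithm 1 uses $K\le1+12\int_{-\pi}^\pi d\theta/s(\theta)$ arcs and runs in time $\tilde O(mK)$. For every query $g$, its answer is within $K(2^{-d_0}+d_0\zeta)\|b\|$ of $g(\gamma W)b$.*

*Proof.* **Norm estimates.** Draw a Gaussian vector $\eta$, take $q=\Theta(\log N)$, and set

$$\nu_k=\big(\|(R_k^*R_k)^q\eta\|/\|\eta\|\big)^{1/(2q)} .$$

Except with probability $N^{-c}$, for any chosen constant $c$, the component of $\eta$ along a top right singular vector is at least $\|\eta\|/N^{O(1)}$. The numerator then lies between $\|R_k\|^{2q}\|\eta\|/N^{O(1)}$ and $\|R_k\|^{2q}\|\eta\|$.

Since $\|R_k\|\ge1/2$, inexact solves change the numerator by at most $((1+2\zeta)^{2q}-1)\|R_k\|^{2q}\|\eta\|$. For large $c_0$ this is less than half the lower bound. So $\nu_k$ is within a factor $2$ of $\|R_k\|$, and

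$$s(\theta_k)/8\le h_k\le s(\theta_k)/2 .$$

While this holds there are $O(1/\beta)$ arcs, so a union bound covers all the estimates.

**Number of arcs.** The function $s$ is $1$-Lipschitz, so $s\le\frac32s(\theta_k)$ on arc $k$. Every arc except possibly the last thus contributes at least $1/12$ to the integral. Each arc takes $O(\log N)$ solves.

**Accuracy.** On arc $k$ we have $|z-z_k|\le h_k$ and $\|h_kR_k\|\le1/2$. Hence

$$(zI-\gamma W)^{-1}=\frac1{h_k}\sum_{j\ge1}\Big(\frac{z_k-z}{h_k}\Big)^{j-1}(h_kR_k)^j .$$

Substituting into (3) gives $g(\gamma W)=\sum_k\sum_{j\ge1}c_{k,j}(h_kR_k)^j$, with $|c_{k,j}|\le1/(2\pi)$. The terms with $j>d_0$ contribute at most $K2^{-d_0}$.

Each step from $y_{k,j}$ to $y_{k,j+1}$ at least halves the existing error and adds at most $\zeta\|y_{k,j}\|$, because $h_k\le1$. So every stored vector has error at most $2\zeta\|b\|$. Summing over $k$ and $j$ gives the bound. $\square$

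*Proof of Theorem 1.1.* Build $A$ by Lemma 2.4, and put $\hat P=D^{-1}A$. Extend $p$ and $f$ by zero on the extra state.

Walks under $P$ and $\hat P$ can be coupled to agree for $\ell$ steps with probability at least $1-2\beta\ell$. Also $\gamma^\ell\ge1-\beta\ell$. So replacing $P$ by $\gamma\hat P$ changes the desired vector by at most $5\beta\ell\le\epsilon/4$, in the relevant norm. The exponential is the average of these powers over a Poisson variable $\ell$ of mean $\tau$. Its error is therefore at most $5\beta\tau\le\epsilon/4$.

With $W=D^{-1/2}AD^{-1/2}$, we have

$$g(\gamma\hat P^\top)p=D^{1/2}g(\gamma W^\top)D^{-1/2}p,\qquad g(\gamma\hat P)f=D^{-1/2}g(\gamma W)D^{1/2}f .$$

Run Algorithm 1 on $(W^\top,D^{-1/2}p)$ or on $(W,D^{1/2}f)$. Rescale the stored vectors and drop the extra coordinate. The rescaling and the change of norm cost a factor $N^{O(1)}$. By Lemma 6.1, suitable constants in $d_0$ and $c_0$ make the remaining error at most $\epsilon/2$.

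By Corollary 5.4, $K=\tilde O(r)$. This bounds both the running time and the number of vectors. Each coefficient takes $\tilde O(1)$ time by Appendix B. $\square$

**Remark 6.2.** Theorem 1.1 shows that the whole trajectory of a lazy chain up to time $t$ stays close to a subspace of dimension $\tilde O(\sqrt n)$. This dimension is optimal up to logarithms. On the lazy directed $n$-cycle, the laws at times spaced $\sqrt n\log n$ apart, up to time $n$, are concentrated on disjoint arcs.

## 7 Lower Bounds

*Proof of Theorem 1.2.* By color coding [AYZ95], it suffices to solve $O(\log m)$ layered instances. In such an instance the vertices are split into $V_0,\dots,V_{k-1}$, and all arcs go from $V_i$ to $V_{i+1\bmod k}$. We may assume $|V_0|\le m$.

Redirect the arcs entering $V_0$ to a new copy of $V_0$. A vertex $u\in V_0$ then lies on a $k$-cycle exactly when it reaches its copy $u'$. Give all these arcs weight $1$.

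**Construction.** Fix $S=\{u_1,\dots,u_q\}\subseteq V_0$ and a spacing $w\ge1$, and let $T=qw+k+2$. Add the following.

1. Two paths $a_0\to\dots\to a_{qw}$ and $b_0\to\dots\to b_{qw}$, with arcs of weight $q$.
2. Arcs $a_{iw}\to u_i$ and $u_i'\to b_{iw}$ of weight $1$, for $i=1,\dots,q$.
3. A return path of length $T+w$. Each vertex outside it with surplus in-weight sends the surplus to its first vertex. Each vertex outside it with surplus out-weight receives the difference from its last vertex. The arcs of the return path carry the total surplus.

The result is Eulerian. Keep the component of $a_0$, which is strongly connected and contains $b_{qw}$. It has $O(m+qw)$ arcs, with integer weights $O(m)$. Let $P$ be its walk matrix, and put $x_j=(P^j)_{a_0,b_{qw}}$.

**Gap.** A walk from $a_0$ to $b_{qw}$ that enters the return path has length greater than $T+w$. Any other such walk passes from some $u_i$ to some $u_{i'}'$, and has length $T+(i-i')w$. So if no vertex of $S$ lies on a $k$-cycle, then $x_j=0$ whenever $|j-T|<w$.

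Suppose instead that $u_i$ lies on a $k$-cycle, and follow the corresponding walk of length $T$. Each of the two long paths is followed with probability at least $(1+1/q)^{-q}\ge1/e$. Each of the other $k+2$ arcs is taken with probability at least $1/(m+1)$. Hence

$$x_T\ge e^{-2}(m+1)^{-(k+2)}.$$

**General walks.** Take $S=V_0$ and $w=1$. One estimate of $x_T$ to error $m^{-(k+4)}$ decides the instance for large $m$.

**Lazy and continuous-time walks.** Take $w=\lceil\sqrt m\log m\rceil$. Split $V_0$ into $O(w)$ sets $S$ of size at most $\lceil m/w\rceil$, so that $T=O(m)$.

The $(a_0,b_{qw})$ entry of $((I+P)/2)^{2T}$ or of $e^{T(P-I)}$ equals $\mathbb E\,x_X$. Here $X$ is binomial or Poisson, respectively, with mean $T$. In both cases

$$\Pr[X=T]\ge\frac1{3T},\qquad\Pr[|X-T|\ge w]\le e^{-\Omega(\log^2m)}.$$

So the entry is $\Omega(m^{-(k+3)})$ if $S$ meets a $k$-cycle, and $m^{-\omega(1)}$ otherwise. One estimate to error $m^{-(k+4)}$ per set $S$ decides the instance. The total time is $m^{c+1/2}\log^{O(1)}m$. $\square$

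## Appendix A: Reduction to Eulerian Graphs

*Proof of Lemma 2.4.* Let $x=(I-\gamma P^\top)^{-1}\mathbf 1$. Then $x\ge\mathbf 1$ and $\|x\|_1=n/\beta$. Put $\Gamma=\lceil8n/\beta\rceil$. By Theorem 2.3 and rounding, we obtain an integer vector $d$ with $\|d-\Gamma x\|_1\le\Gamma/4$. Entrywise,

$$d\ge\tfrac34\Gamma\mathbf 1\ge\tfrac n\beta\mathbf 1,\qquad d-\gamma P^\top d\ge\tfrac\Gamma2\mathbf 1 .$$

Set $A_{uv}=\lfloor\gamma d_uP_{uv}\rfloor$. The sum of row $u$ falls short of $d_u$ by an amount in $[\beta d_u,2\beta d_u]$. The sum of column $v$ falls short of $d_v$ by a positive amount. Both kinds of deficit have the same total $F$.

Add a state $\circ$. Let $A_{u\circ}$ be the deficit of row $u$, let $A_{\circ v}$ be the deficit of column $v$, and let $A_{\circ\circ}=F$. The matrix is now Eulerian, and it is strongly connected through $\circ$. Its entries are integers bounded by $N^{O(1)}$.

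For original states $u,v$ we have $A_{uv}/d_u\le P_{uv}$, and the missing mass in each row is at most $2\beta$. This proves property 2. If $P$ is lazy, then $A_{uu}/d_u\ge1/2-2\beta\ge1/4$. The loop at $\circ$ carries half of its degree. This proves property 3. $\square$

## Appendix B: Coefficients and Precision

**Coefficients.** Each $c_{k,j}$ is the integral of $g$ times a polynomial $\psi$ of degree less than $d_0$. We evaluate an antiderivative at the two ends of the arc.

- For $g=z^\ell$, expand $\psi$ in monomials and integrate each term.
- For $g=e^{\tau(z-1)}$ with $\tau\ge1$, an antiderivative is $g(z)\sum_{i\ge0}(-1)^i\psi^{(i)}(z)/\tau^{i+1}$.
- For $\tau<1$, replace $g$ by the first $O(\log N)$ terms of its Taylor series.

Since $h_k\ge\beta/8$, all intermediate quantities are at most $2^{O(\log^2N)}$. So $O(\log^2N)$ bits give each coefficient to error $N^{-c}$, for any constant $c$, in $\tilde O(1)$ time.

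**Vectors.** Rounding $P$ and the input vector to $O(\log N)$ bits changes the answer by less than $\epsilon/4$. Algorithm 2 has $O(\log N)$ stages of constant norm, so it amplifies rounding errors by at most $N^{O(1)}$. The iteration in Theorem 3.1 contracts in a norm within a factor $N^{O(1)}$ of the Euclidean norm. Rounding errors are therefore absorbed into $\zeta$, and Lemma 6.1 already allows an arbitrary error of that size in every solve.
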